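# A proof of Schwartz's conjecture on complex hyperbolic triangle groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex hyperbolic $(p,q,r)$ triangle group representation is discrete and faithful if and only if neither $I_1I_3I_2I_3$ nor $I_1I_2I_3$ is elliptic. Schwartz conjectured this in 2002. The proof covers all $(p,q,r)$ and uses no machine computation.

## 1. Introduction

Let $V=\mathbb C^3$ carry a Hermitian form $\langle\cdot,\cdot\rangle$ of signature $(2,1)$, antilinear in the first variable. Put $J(x)=\langle x,x\rangle$. The complex hyperbolic plane is $\mathbb B=\{J<0\}/\mathbb C^*$. A vector $n$ with $J(n)=1$ defines the *reflection* $x\mapsto x-2\langle n,x\rangle n$, whose fixed complex line is its *mirror*.

Let $3\le p\le q\le r\le\infty$ with $1/p+1/q+1/r<1$, and let
$$\Delta=\langle I_1,I_2,I_3\mid I_i^2=(I_2I_3)^p=(I_3I_1)^q=(I_1I_2)^r=1\rangle .$$
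A *complex hyperbolic $(p,q,r)$ triangle group representation* is a homomorphism $\Delta\to \mathrm{PU}(2,1)$ sending the generators to reflections whose mirrors form a triangle with the corresponding angles $\pi/p,\pi/q,\pi/r$. Up to conjugacy these representations form a one-parameter family. (For $p=2$ there are no deformations.)

**Theorem A.** *A complex hyperbolic $(p,q,r)$ triangle group representation is discrete and faithful if and only if neither $W_A=I_1I_3I_2I_3$ nor $W_B=I_1I_2I_3$ has elliptic image.*

This is Conjecture 5.1 of Schwartz's ICM address [S2]. To our knowledge, it was previously known in the following cases.

- The ideal case $(\infty,\infty,\infty)$ is the Goldman–Parker conjecture [GP]. It was proved by Schwartz [S1, S3], and a short proof was recently given by Gongopadhyay and Pratoussevitch [GoP].
- Schwartz [S4] proved it for sufficiently large $p$, with no effective bound.
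- It holds for $(3,3,n)$ by Parker–Wang–Xie [PWX], for $(3,3,\infty)$ by Parker–Will [PW], for $(3,n,\infty)$ by Xu–Wang–Xie [XWX], and for $(4,4,\infty)$ by Jiang–Wang–Xie [JWX].

Xu and Zhang [XZ] give a sufficient condition for $(n,\infty,\infty)$. Ma and Xie [MX], whose paper was our starting point, treat $(4,4,n)$ at the parameter where $W_A$ is parabolic and identify the manifold at infinity. We do not study manifolds at infinity here.

We deduce Theorem A from a discreteness criterion that also applies to unfaithful representations. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. A *triple* is an ordered triple $(s_1,s_2,s_3)$ of reflections whose vectors $n_1,n_2,n_3$ form a basis of $V$. Define real numbers $u_i,\eta,\sigma$ by
$$\operatorname{tr}(s_js_k)=u_i-1,\qquad \operatorname{tr}(s_1s_2s_3)=1+\eta+\mathrm i\sigma .$$
A *Markoff move* replaces one entry $u_i$ of $(u_1,u_2,u_3)$ by
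$$u_i'=(u_j-2)(u_k-2)+4+2\eta-u_i. \tag{1}$$
Let $\mathcal U$ be the set of all entries obtained by finite sequences of Markoff moves, with $\eta$ fixed.

**Theorem B.** *Suppose that*

1. *$\sigma\ne0$ and $s_1s_2s_3$ is loxodromic;*
2. *every bounded subset of $\mathcal U$ is finite;*
3. *$\mathcal U\cap[0,4]$ is nonempty and consists of numbers $4\cos^2(\pi/N)$ with integers $N\ge3$.*

*Then $\Gamma=\langle s_1,s_2,s_3\rangle$ is discrete in $\mathrm{PU}(2,1)$.*

**Method.** The Cayley transform of a conjugate $W$ of $s_1s_2s_3$ gives a Hermitian form $Q_W$. We build an abstract 4-manifold $Y$, immersed in $\mathbb B$, that is locally a Voronoi diagram for these forms. A convexity argument shows that certain distance-like functions on $Y$ have no saddle points. A mountain pass argument then gives discreteness. We never need to check that distant faces are disjoint.

The faces are modelled on the pyramids of Deraux, Parker and Paupert [DPP]. The use of Markoff moves follows Bowditch [B]. The convexity argument is inspired by the local-to-global principle of Behnke and Peschl for linear convexity [BP].

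## 2. Triples and their Hermitian forms

### Coordinates

For a triple put $b_{ij}=-2\langle n_i,n_j\rangle$ for $i\neq j$, and $P=b_{12}b_{23}b_{31}$. Expanding the traces gives
$$u_i=|b_{jk}|^2,\qquad \sigma=\operatorname{Im}P,\qquad \eta=u_1+u_2+u_3+\operatorname{Re}P-4,\qquad u_i'=u_i+u_ju_k+2\operatorname{Re}P. \tag{2}$$
Also $u_i'=4|\langle n_j,s_in_k\rangle|^2$. The Gram determinant of the $n_i$ is $-\eta/4$, so $\eta>0$.

Write $x=\sum c_in_i$. The reflection $s_i$ changes only the coordinate $c_i$. Its new value $c_i'$ satisfies
$$c_i+c_i'=b_{ij}c_j+b_{ik}c_k,\qquad J(x)=\tfrac12\sum\bar c_i(c_i-c_i'). \tag{3}$$
Define Hermitian forms
$$w_i=\operatorname{Im}(b_{jk}\bar c_jc_k),\qquad \tilde w_i=\operatorname{Im}\big(\overline{b_{ik}c_k}\,b_{ij}c_j\big),\qquad \kappa=\sigma|c_3|^2 .$$

If $W\in \mathrm U(2,1)$ does not have eigenvalue $1$, put
$$K_W=\mathrm i(1+W)(1-W)^{-1},\qquad Q_W(x)=\langle x,K_Wx\rangle .$$
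Then $Q_W$ is a Hermitian form and $Q_{g^{-1}Wg}=Q_W\circ g$. The *vertices* of a triple are
$$W_1=s_3s_1s_2,\qquad W_2=s_1s_2s_3,\qquad W_3=s_2s_3s_1 .$$
Write $Q_i=Q_{W_i}$ and $Q_i'=Q_i\circ s_i$.

**Lemma 2.1.** *The forms $Q_i$ are defined, and*
$$Q_i=w_j+w_k-w_i,\qquad Q_1-Q_2=2\operatorname{Im}(\bar c_3c_3'),\qquad Q_i'-Q_i=2(\tilde w_i-w_j-w_k), \tag{4}$$
$$\tilde w_1\tilde w_2=u_3w_1w_2+\kappa w_3. \tag{5}$$

*Proof.* Let $S$ be the upper unitriangular matrix with entries $-b_{ij}$ above the diagonal. Then $S+S^*$ is twice the Gram matrix. Applying $s_3,s_2,s_1$ in turn gives the classical formula $SW_2=-S^*$, so $S(1-W_2)=S+S^*$. Thus $1-W_2$ is invertible and $2\langle x,(1-W_2)^{-1}x\rangle=c^*Sc$. Hence
$$Q_2=-\operatorname{Im}(c^*Sc)=w_3+w_1-w_2 .$$
The formulas for $Q_1,Q_3$ follow by cyclic symmetry. The rest of (4) follows from (3), which gives $w_j+w_j\circ s_i=w_k+w_k\circ s_i=\tilde w_i$.

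For (5), rescale $n_2$ so that $b_{12}$ is real. Then (5) is $u_3$ times the Plücker relation for the four vectors $b_{13}c_3,\ c_1,\ c_2,\ b_{23}c_3$ of $\mathbb C=\mathbb R^2$, with area form $\operatorname{Im}(\bar zz')$. ∎

### Triangles, edges and blocks

Until the end of Section 5 we assume the hypotheses of Theorem B. After complex conjugation, $\sigma>0$. In particular all $b_{ij}\neq0$.

Let $\mathcal T$ be the set of triples obtained from the given one by the following operations and their inverses:

- *rotation:* $(s_1,s_2,s_3)\mapsto(s_2,s_3,s_1)$;
- *mutation:* $(s_1,s_2,s_3)\mapsto(s_2,s_2s_1s_2,s_3)$;
- *flip:* $(s_1,s_2,s_3)\mapsto(s_3s_1s_3,s_3s_2s_3,s_3)$.

All these triples generate $\Gamma$. Their vertices are all conjugate, so they have the same $\eta$ and $\sigma$. Mutation sends $(u_1,u_2,u_3)$ to $(u_2',u_1,u_3)$, so their numbers $u_i$ lie in $\mathcal U$.

Let $G\subset\mathrm{PU}(2,1)$ be the stabilizer of $\mathcal T$ under conjugation. It contains $\Gamma$, because the operations commute with conjugation. Two triples of $\mathcal T$ with the same $(u_1,u_2,u_3)$ have the same $P$. They therefore have the same Gram matrix after rescaling the $n_i$, and so are conjugate under $G$.

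A *triangle* is a triple of $\mathcal T$ up to rotation. Its three vertices are distinct, since $w_1,w_2,w_3$ are linearly independent. An *edge* is an orbit in $\mathcal T$ under mutation and flip. Its *endpoints* are $W_1$ and $W_2$, which mutation fixes and flip exchanges. A triangle has three edges $e_1,e_2,e_3$, where $e_i$ is the edge of the rotated triple ending in $s_i$.

Fix a triple $T=(s_1,s_2,s_3)\in\mathcal T$ and put $R=s_1s_2$. Let $N$ be the order of $R$. Either $u_3=4\cos^2(\pi/N)$ with $3\le N<\infty$, or $u_3>4$ and $N=\infty$. Indices $l,m$ are taken modulo $N$. Let $T_m$ be the $m$-th mutation of $T$, and put
$$A_m=R^{-m}W_2R^m,\qquad B_m=R^{-m}W_3R^m,\qquad \alpha_m=Q_{A_m},\qquad \beta_m=Q_{B_m}.$$
Since $T_m=(R^{-m}s_1,R^{-m}s_2,s_3)$, its vertices are $A_1,A_0,B_m$. Moreover
$$\alpha_0=Q_2,\quad \alpha_1=Q_1,\quad \beta_0=Q_3,\quad \beta_{-1}=Q_1',\quad \beta_1=Q_2'.$$
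The triangles on the edge $e_3$ are the $T_m$ and their flips.

The *block* of $T$ is the set of conjugates of the $T_m$ by elements of $\langle s_1,s_2\rangle$. It has the combinatorics of the join of two $N$-gons.

**Lemma 2.2.** *The vertices $A_l,B_m$ are all distinct. The block consists of exactly one triangle for each vertex set $\{A_l,A_{l+1},B_m\}$ or $\{B_m,B_{m+1},A_l\}$. Two triangles of the block with two common vertices have the same edge joining those vertices.*

*Proof.* If $A_l=A_0$, then $R^ln_3=n_3$, because $R$ preserves the coordinate $c_3$. When $R^l\ne1$, its fixed vectors are orthogonal to $n_1$, so this is impossible. Since $s_1A_ms_1=B_{-m}$, the $B_m$ are also distinct.

The triangle $R^{-l}T_{m-l}R^l$ has vertices $A_l,A_{l+1},B_m$, so $A_l\neq B_m$. Conjugation by $s_1$ gives the second family of triangles.

By symmetry, it suffices to prove the last assertion for the pairs $\{A_0,A_1\}$ and $\{A_0,B_0\}$. The first pair lies exactly in the $T_m$, which all have the edge $e_3$. The second lies in four triangles: $(s_2,s_3,s_1)$, its inverse mutation $(s_2s_3s_2,s_2,s_1)$, and their conjugates by $s_1$. These all have the edge $e_1$. ∎

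For a sequence $\gamma$ write $L\gamma_m=\gamma_{m+1}+\gamma_{m-1}-(u_3-2)\gamma_m$.

**Lemma 2.3.** *At every $x\in V$, the sequences $L\alpha$ and $L\beta$ are constant, and $L\alpha+L\beta=2\kappa$. Each of the sequences $\alpha,\beta$ has the following properties.*

- *Every local minimum is a global minimum.*
- *Unless the sequence is constant, a minimum is attained at only one index or at two consecutive indices.*
- *If $N=\infty$, the sequence is monotone on each side of a minimum.*

*Proof.* By (3),
$$c_2(Rx)+c_2(R^{-1}x)=(u_3-2)c_2+(b_{21}b_{13}+2b_{23})c_3 .$$
Hence $w_1\circ R+w_1\circ R^{-1}=(u_3-2)w_1+\kappa$. The same identity holds for $w_2$. Since $2w_1\circ R^m=\alpha_m+\beta_m$ and $2w_2\circ R^m=\alpha_{m+1}+\beta_m$, we get
$$L\alpha_m+L\beta_m=2\kappa=L\alpha_{m+1}+L\beta_m .$$
This proves the first assertion. Each sequence therefore has the form $a+b\cos(2\pi m/N+\vartheta)$ if $N<\infty$, and $a+b\lambda^m+b'\lambda^{-m}$ with $\lambda>1$ if $N=\infty$. The listed properties follow. ∎

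## 3. Faces

For an edge $e$ with endpoints $W,W'$, let $F_e\subset\mathbb P(V)$ be the set where
$$0<Q_W=Q_{W'}\le Q_{W''}$$
for the third vertex $W''$ of every triangle on $e$. For a triangle $T$, let $F_T$ be the set where
$$0<Q_1=Q_2=Q_3\le\min(Q_1',Q_2',Q_3').$$
On either set, $w$ denotes the common value. We use the same letter for a vector and its projective class.

**Lemma 3.1.** *Let $T=(s_1,s_2,s_3)$ and $e=e_3$.*

*(a) $F_T=\{x\in F_e: Q_3=w\}$. On $F_T$ we have $c_i\neq0$ and*
$$c_i'=(1+\xi_i)c_i,\qquad \xi_i:=\frac{Q_i'-Q_i}{2w}\ge0,\qquad \sigma|c_i|^2=w\big((2+\xi_j)(2+\xi_k)-u_i\big). \tag{6}$$

*(b) $F_e$ is the union of the real segments $[x_0,s_3x_0]$ with $x_0\in F_{T_m}$ for some $m$. On each segment $w$ is constant and $c_3'/c_3$ is a positive real number.*

*(c) On $F_e$ we have $\alpha_{-1}=\alpha_2\ge w$, with equality only if $s_1x=s_2x=x$.*

*(d) Each $x\in F_e$ has a neighbourhood on which all the defining inequalities of $F_e$ that are strict at $x$ remain strict.*

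*Proof.* Let $x$ lie in $F_e$ or in $F_T$. By (4), $w_3=w$ and $\tilde w_3=w+(Q_3+Q_3')/2\ge2w$. Hence $c_3+c_3'\neq0$, and the equation $Q_1=Q_2$ says that
$$c_3=\theta(c_3+c_3')\quad\text{for some }\theta\in\mathbb R .$$
Let $\tilde w^{(m)}$ be the form $\tilde w_3$ of $T_m$. The coordinate $c_3$ is the same for all $T_m$, and the quantities $w$, $\tilde w^{(m)}$ and $c_3+c_3'$ depend only on $x$ modulo $n_3$. For $T_m$, both $w_1$ and $w_2$ equal
$$\mu_m:=\tfrac12(w+\beta_m)=\theta\,\tilde w^{(m)} .$$
Replacing $x$ by $s_3x$ replaces $\theta$ by $1-\theta$. So the inequalities defining $F_e$ are
$$\theta\,\tilde w^{(m)}\ge w,\qquad(1-\theta)\,\tilde w^{(m)}\ge w\qquad\text{for all }m. \tag{7}$$
Identities (4) and (5) for $T_m$ give
$$(\mu_{m-1}+\mu_m)(\mu_m+\mu_{m+1})=u_3\mu_m^2+\kappa w. \tag{8}$$

(a) Let $x\in F_T$. Then $\beta$ has a local minimum at $0$, so $\mu_m\ge w$ for all $m$ by Lemma 2.3. Also $\tilde w_3=(2+\xi_3)w$, so $\theta=1/(2+\xi_3)\in(0,\frac12]$. Thus (7) holds, $c_3\ne0$ and $c_3'=(1+\xi_3)c_3$. The last formula in (6) is (5), and the other indices follow by rotation. Conversely, $Q_1',Q_2',Q_3'$ all occur in the inequalities defining $F_e$, which gives the other inclusion.

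(b) Let $x\in F_e$. If $u_3>4$, then (8) and the AM–GM inequality give
$$\mu_{m-1}-2\mu_m+\mu_{m+1}\ge(2\sqrt{u_3}-4)w>0 .$$
So $\mu_m\to\infty$ as $m\to\pm\infty$. Thus in all cases $\tilde w^{(m)}$ attains a minimum. Put $\theta_0=w/\min_m\tilde w^{(m)}>0$. Then (7) says $\theta_0\le\theta\le1-\theta_0$, and the point with $\theta=\theta_0$ lies in some $F_{T_m}$ by (a). This proves (b).

(c) Replace $T$ by a $T_m$ so that $\mu_0$ is minimal, and put $d_\pm=\mu_{\pm1}-\mu_0\ge0$. Lemma 2.3 gives $\alpha_{-1}=\alpha_2$ and $(\alpha_2-w)/2=\kappa-L\mu_0$. Combining this with (8) yields
$$\tfrac12\mu_0(\alpha_2-w)=\kappa(\mu_0-w)+\mu_0(d_++d_-)+d_+d_-\ \ge0 .$$
Since $\kappa>0$, equality forces $\mu_0=w$ and $d_\pm=0$. Then $x\in F_T$ and $\xi_1=\xi_2=0$.

(d) This is clear if $N<\infty$. Otherwise choose $m$ with $\beta_{\pm(m+1)}>\beta_{\pm m}>w$ at $x$. These inequalities persist near $x$, and by Lemma 2.3 they control all indices of larger absolute value. Argue in the same way for the flipped triangles. ∎

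**Lemma 3.2.** *Every $F_e$ lies in $\mathbb B$, and the function $h=w/|J|$ satisfies $h\le\sigma/\eta$ there. For each $\varepsilon>0$, the set $\{(e,x):x\in F_e,\ h(x)\ge\varepsilon\}$ is compact modulo $G$.*

*Proof.* On $F_T$, (3) and (6) give $J=-\frac12\sum\xi_i|c_i|^2$. This is negative, because no nonzero vector is fixed by all three reflections.

Put $\Xi_2=\xi_1\xi_2+\xi_2\xi_3+\xi_3\xi_1$ and $\Xi_3=\xi_1\xi_2\xi_3$. The matrix with diagonal entries $2+\xi_i$ and off-diagonal entries $-b_{ij}$ annihilates $(c_1,c_2,c_3)$. Its determinant vanishes, so
$$\Xi_3+2\Xi_2+\sum(4-u_i)\xi_i=2\eta. \tag{9}$$
By (6), $-2\sigma J/w=\sum(4-u_i)\xi_i+4\Xi_2+3\Xi_3$. Therefore
$$h=\frac{\sigma}{\eta+\Xi_2+\Xi_3}\qquad\text{on }F_T. \tag{10}$$

A segment $[x_0,s_3x_0]$ is parallel to $\mathbb Cn_3$, so $J$ is convex along it. Hence $J\le J(x_0)<0$ and $h\le h(x_0)$ on the segment. By Lemma 3.1(b), it remains to show that the sets $F_T\cap\{h\ge\varepsilon\}$ are compact, and are nonempty for only finitely many $(u_1,u_2,u_3)$.

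On such a set $\Xi_2+\Xi_3\le\sigma/\varepsilon$. If $\xi_i\to\infty$ for a fixed $T$, then $\xi_j,\xi_k\to0$. This contradicts (9), since $u_i\neq4$. So the $\xi_i$ are bounded. With the normalization $w=1$, (6) then bounds the $c_i$, which proves compactness.

For finiteness, hypothesis 2 shows that it suffices to bound the $u_i$. It also shows that $\mathcal U$ has positive distance from $4$. If all $u_i>4$, then (9) bounds the $\xi_i$ uniformly, and (6) gives $u_i<(2+\xi_j)(2+\xi_k)$. If, say, $u_3<4$, then (2) and $|P|^2=u_1u_2u_3$ give
$$\eta+4\ge(u_1+u_2)\big(1-\tfrac12\sqrt{u_3}\big).$$
In both cases the $u_i$ are bounded. ∎

Call a triangle $T$ *tied* at $x$ if $x\in F_T$. On the set of edges $e$ with $x\in F_e$, take the equivalence relation generated by lying on a common tied triangle. Its classes are the *clusters* at $x$.

**Lemma 3.3.** *A cluster at $x$ is one of the following.*

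*(i) The set of edges of a simplex on two, three or four vertices of a block.*

*(ii) The set of all edges of the block of a triple with $N<\infty$ and $s_1x=s_2x=x$.*

*Proof.* If no edge of the cluster lies on a tied triangle, the cluster is a single edge. Otherwise let $T$ be a tied triangle. By Lemma 2.3, the number of tied $T_m$ is $1$, $2$ or $N$, according as none, one or both of $\xi_1,\xi_2$ vanish. By (7), the flips of these triangles are tied if $\xi_3=0$, and no flip is tied if $\xi_3>0$. This counts the tied triangles on $e_3$. The same count applies to $e_1$ and $e_2$.

Suppose some triangle of the cluster has two vanishing $\xi_i$, say $\xi_1=\xi_2=0$. Then $\xi_3>0$, and $u_3<4$ by (6). The point $x$ is fixed by $\langle s_1,s_2\rangle$, so every triangle of the block is tied. The count gives $N$ tied triangles on each edge $A_lA_{l+1}$ or $B_mB_{m+1}$, and four on each edge $A_lB_m$. These all belong to the block, so we are in case (ii).

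Now suppose that each triangle of the cluster has at most one vanishing $\xi_i$. If $T$ has none, it is the only tied triangle on each of its edges. If $\xi_2=0$, then the four triangles on $A_0,A_1,B_0,B_1$ are tied. The count shows that their edges lie on no other tied triangle. In both cases we obtain (i). ∎

**Lemma 3.4.** *Let $C$ be the vertex set of a cluster at $x$. For $y$ near $x$, let $C(y)$ be the set of $W\in C$ minimizing $Q_W(y)$. Then for all $y$ sufficiently near $x$:*

*(a) $W\in C(y)$ if and only if $Q_W(y)\le Q_{W'}(y)$ for every neighbour $W'$ of $W$ in the cluster.*

*(b) For an edge $e$ of the cluster, $y\in F_e$ if and only if both endpoints of $e$ lie in $C(y)$.*

*(c) If $y\ne x$ and $|C(y)|\ge2$, the edges of the cluster with both endpoints in $C(y)$ form a cluster of type (i) at $y$, with vertex set $C(y)$.*

*Proof.* By Lemma 3.1(d), only triangles tied at $x$ impose conditions near $x$. This proves the lemma for clusters of type (i).

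For type (ii), statement (a) follows from Lemma 2.3. So does (b) for the edge $A_0B_0$, whose tied triangles have third vertices $A_{\pm1}$ and $B_{\pm1}$. For the edge $A_0A_1$, use Lemma 3.1(c) as well. The other edges follow by symmetry.

Finally, suppose $C(y)$ contains three of the $A_l$, or two nonconsecutive ones. Then $\alpha(y)$ is constant, so $y\in F_{e_3}$, and Lemma 3.1(c) gives $y=x$. The same holds for the $B_m$. So for $y\neq x$ the set $C(y)$ spans a simplex of the block, and (c) follows from (b) and Lemma 3.1(a). ∎

## 4. The manifold $Y$

For a vertex $W$ put $M_W=W+W^{-1}-2-\eta$ and $\varphi_t^W=\exp(tM_W)$.

We will use the reverse Cauchy–Schwarz inequality. If a Hermitian form $H$ has at most one positive eigenvalue and $H(x)>0$, then
$$H(x)H(X)\le|H(x,X)|^2. \tag{11}$$
The inequality is strict if $H$ is nondegenerate and $X\notin\mathbb Cx$.

The next lemma is where we use that the vertices are loxodromic.

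**Lemma 4.1.** *(a) For every $a\ge0$, the form $Q_W-aJ$ has signature $(1,2)$.*

*(b) Let $J(x)<0<Q_W(x)$. There is a first time $\tau_W(x)>0$ at which $Q_W(\varphi_t^Wx)=0$, and it is bounded independently of $W$ and $x$. For $0\le t<\tau_W(x)$, the point $\varphi^W_tx$ lies in $\mathbb B$ and $Q_W/|J|$ is nonincreasing in $t$.*

*Proof.* We drop the index $W$. Since $\det W=-1$ and $\operatorname{tr}W^{-1}=\overline{\operatorname{tr}W}$, the Cayley–Hamilton theorem gives $(W+1)M=\mathrm i\sigma(W-1)$. That is,
$$KM=\sigma .$$
The loxodromic $W$ has two null eigenvectors, with eigenvalues off the unit circle. It also has a positive eigenvector orthogonal to both, with eigenvalue on the unit circle. So $K$, and hence $M$, has two nonreal conjugate eigenvalues. Call those of $M$ $\nu$ and $\bar\nu$. The third eigenvalue of $M$ satisfies $\nu_0\le-\eta<0$.

The only real eigenvalue of $K$ is therefore $\sigma/\nu_0<0$. So $Q-aJ$ is nondegenerate for all $a\ge0$, and it has the signature of $-J$. This proves (a).

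In the eigenbasis,
$$Q(\varphi_tx)=-a_0e^{2\nu_0t}+\operatorname{Re}(a_1e^{2\nu t})\qquad\text{with }a_0\ge0 .$$
Hence $\tau(x)\le\pi/|\operatorname{Im}\nu|$. Along the flow, $\dot Q=2\sigma J$ and $\dot J=(2/\sigma)Q(Mx)$. Since $Q(x,Mx)=\sigma J(x)$, inequality (11) gives
$$\frac{d}{dt}\frac JQ=\frac{2}{\sigma Q^2}\big(Q(x)Q(Mx)-\sigma^2J(x)^2\big)\le0$$
as long as $Q>0$. This proves (b). ∎

**Lemma 4.2.** *Let $e$ have endpoints $W,W'$, and let $x\in F_e$. Then $Q_{W'}-Q_W$ has positive derivative along $\varphi^W$ at $x$.*

*Proof.* After a flip we may assume $W=W_2$ and $W'=W_1$. Put $E=Q_1-Q_2$ and $z_m=c_3(W^mx)$. Then $z_0=c_3$ and $z_1=c_3'$, so by (4)
$$E(W^mx)=2\operatorname{Im}(\bar z_mz_{m+1}).$$
By Lemma 3.1(b), $z_1=\lambda z_0$ with $\lambda>0$. Along the flow, $\dot z_m=z_{m+1}+z_{m-1}-(2+\eta)z_m$. Therefore
$$\dot E=2\operatorname{Im}(\bar z_{-1}z_1+\bar z_0z_2)=\lambda E(W^{-1}x)+\lambda^{-1}E(Wx).$$
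Now $WW'W^{-1}=A_{-1}$ and $Wx=Rs_3x$, so
$$E(W^{-1}x)=\alpha_{-1}(x)-w,\qquad E(Wx)=\alpha_2(s_3x)-w .$$
Both are nonnegative by Lemma 3.1(c). If both vanished, $x$ and $s_3x$ would both be fixed by $s_1$ and $s_2$. Then $s_3x-x\in\mathbb Cn_3$ would be orthogonal to $n_1$, hence zero. So $x$ would be fixed by all three reflections, which is impossible. ∎

We now attach flow lines to both sides of every face. Consider the quadruples $(e,W,x,t)$, where $W$ is an endpoint of $e$, $x\in F_e$ and $0\le t<\tau_W(x)$. Identify $(e,W,x,t)$ with $(e',W',x,t)$ when $e$ and $e'$ lie in the same cluster at $x$ and either $W=W'$ or $t=0$. Let $Y$ be the quotient space. The group $G$ acts on $Y$. Define
$$D(e,W,x,t)=\varphi^W_tx,\qquad h(e,W,x,t)=\frac{Q_W}{|J|}\big(\varphi_t^Wx\big).$$
Both maps are continuous, $D$ is equivariant and $h$ is invariant. By Lemmas 3.2 and 4.1, $D$ takes values in $\mathbb B$ and $0<h\le\sigma/\eta$.

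**Proposition 4.3.** *The space $Y$ is Hausdorff and $D:Y\to\mathbb B$ is a local homeomorphism. Moreover:*

*(a) Near any $y\in Y$ we have $h=\min_{W\in C}(Q_W/|J|)\circ D$, where $C$ is a single vertex or the vertex set of a cluster at $D(y)$.*

*(b) For every $\varepsilon>0$, the set $\{h\ge\varepsilon\}$ is compact modulo $G$.*

*(c) There is $y_0\in Y$ with $h(y_0)=\sigma/\eta$ that is isolated in its orbit $\Gamma y_0$. This orbit lies in one component of $Y$, and $D(\Gamma y_0)$ lies in no complex line.*

*Proof.* Fix a cluster at $x$ with vertex set $C$, and a small neighbourhood $U$ of $x$ as in Lemma 3.4. For $W\in C$, let $g_W$ be the minimum of $(Q_{W'}-Q_W)/|J|$ over the neighbours $W'$ of $W$ in the cluster. By Lemma 3.4, the sets $U_W=\{g_W\ge0\}$ cover $U$ and are the regions where $Q_W$ is minimal. The set $Z_W=\{g_W=0\}$ is the union of the $F_e\cap U$ over the edges of the cluster ending at $W$.

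By Lemma 4.2, $g_W$ increases strictly along $\varphi^W$ near $x$. So in a flow box $Z_W$ is a continuous graph. The map $(z,t)\mapsto\varphi_t^Wz$ is therefore a homeomorphism from a neighbourhood of $(x,0)$ in $Z_W\times\mathbb R$ onto a neighbourhood of $x$. Under it, $t\ge0$ corresponds to $U_W$.

By Lemma 3.4(c), the identifications defining $Y$ first assemble the faces at $W$ into $Z_W$, and then glue the $U_W$ exactly as they meet in $U$. So $D$ is a local homeomorphism at points with $t=0$. For $t>0$, compose the same chart on $Z_W\times\mathbb R$ with $\varphi^W_t$. This also proves (a).

Points with different $(x,t)$ are separated by these continuous coordinates. Distinct points with the same $(x,t)$ have charts built from disjoint sets of pairs $(e,W)$. So $Y$ is Hausdorff.

(b) If $h(e,W,x,t)\ge\varepsilon$, then $h(x)\ge\varepsilon$ by Lemma 4.1. So $(e,x)$ lies in a compact set modulo $G$, and $t$ is bounded. Up to time $t$ we have $\dot Q_W=2\sigma J\ge-2\sigma Q_W/\varepsilon$. Hence limits of such quadruples still satisfy $t<\tau_W(x)$, and (b) follows.

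(c) By hypothesis 3 there is a triple $T\in\mathcal T$ with $u_3<4$. Let $o$ be a nonzero vector orthogonal to $n_1$ and $n_2$. It is negative. At $o$ the sequences $\alpha$ and $\beta$ have a single common value $w$, and Lemma 2.3 gives $(4-u_3)w=\kappa>0$. Since $J(o)<0$, (3) gives $c_3'=(1+\xi_3)c_3$ with $\xi_3>0$. Hence $\tilde w_3=(2+\xi_3)w$ and $Q_3'>w$. So $o\in F_T$, with $\xi_1=\xi_2=0$.

Let $y_0$ be the corresponding point of $Y$. By (10), $h(y_0)=\sigma/\eta$. Its cluster has type (ii), so $y_0$ is isolated in its orbit by Lemma 3.4(c). For each $i$, the segment $[o,s_io]\subset F_{e_i}$ joins $y_0$ to $s_iy_0$. So the orbit lies in one component. Finally, $o$, $s_3o$ and $s_1s_3o$ span the same space as $o,n_3,n_1$. This space is $V$, because $c_2(o)\ne0$. ∎

We give $Y$ the smooth structure and Riemannian metric pulled back by $D$.

## 5. Convexity and the proof of Theorem B

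For $v\in\mathbb B$ and $y\in Y$, with $x=D(y)$, put
$$f_v(y)=2\log\frac{|\langle v,x\rangle|^2}{J(v)J(x)}-\log h(y).$$
The first term is an increasing proper function of the distance from $v$ to $x$, and it vanishes at $x=v$. By Proposition 4.3(a), near $y$ we have $f_v=\max_{W\in C}f_W$, where
$$f_W=2\log|\langle v,x\rangle|^2-\log(-J(x))-\log Q_W(x)+\text{const}.$$
All the $f_W$ agree at $y$.

**Lemma 5.1.** *Either some tangent vector $X$ at $y$ satisfies $df_W(X)<0$ for all $W\in C$, or $y$ is a strict local minimum of $f_v$.*

*Proof.* Suppose neither holds. Since the first alternative fails, some convex combination $g=\sum_{W\in C'}a_Wf_W$, with $C'\subset C$ and all $a_W>0$, is critical at $y$. We show that its Hessian is positive definite. This is a contradiction, because $f_v\ge g$ with equality at $y$.

*Step 1: any two vertices of $C'$ are joined by an edge.* This needs proof only for a cluster of type (ii). Since $y$ is not a strict local minimum, there is $X\neq0$ with $df_W(X)\le0$ for all $W\in C$. Equality must hold on $C'$. So the vertices of $C'$ minimize $dQ_W(X)$ over $C$.

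Normalize $c_3(x)=1$ and $c_3(X)=0$. Since $Rx=x$, we have $d\alpha_m(X)=dQ_2(R^mX)$ and $d\beta_m(X)=dQ_3(R^mX)$. Both sequences therefore have the form $b\cos(2\pi m/N+\vartheta)$.

Suppose two nonadjacent vertices are minimizers. Then one sequence is identically zero. The other is nonnegative, so it is zero too. Thus $dw_1$ and $dw_2$ vanish on every $R^mX$, which means
$$c_2(R^mX)\in\mathbb R\,b_{23},\qquad c_1(R^mX)\in\mathbb R\,b_{13}.$$
But $c_2(X)+c_2(RX)=b_{21}c_1(X)$ and $c_1(X)+c_1(R^{-1}X)=b_{12}c_2(X)$. Since $P$ is not real, it follows that $X=0$, a contradiction.

*Step 2: pairs of forms.* Consider the forms $-J$ and $Q_W$ for $W\in C'$. We claim that a positive combination of any two of them has at most one positive eigenvalue, and is nondegenerate if one of the two is $-J$.

For a pair containing $-J$ this is Lemma 4.1(a). For the endpoints of an edge, (4) gives
$$aQ_1+a'Q_2=(a+a')w_3+(a-a')(w_2-w_1).$$
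In the basis $n_i$, this form has trace zero and determinant $\frac14\sigma(a+a')(a-a')^2\ge0$. So it cannot have two positive eigenvalues.

*Step 3: the Hessian.* Rescale each of these forms $H$ so that $H(x)=1$. Represent a nonzero tangent vector by $X$ with $\langle v,X\rangle=0$. Put
$$z_H=H(x,X),\qquad \rho_H=\sqrt{|z_H|^2-H(X)}>0 .$$
Applying (11) to $aH+(1-a)H'$ gives
$$a(1-a)|z_H-z_{H'}|^2\le a\rho_H^2+(1-a)\rho_{H'}^2 .$$
With $a=\rho_{H'}/(\rho_H+\rho_{H'})$ this becomes $|z_H-z_{H'}|\le\rho_H+\rho_{H'}$. The inequality is strict if one form is $-J$.

So the real intervals with centres $\operatorname{Im}z_H$ and radii $\rho_H$ meet pairwise, even when the interval for $-J$ is taken open. They therefore have a common point $\omega$.

The curve $x(t)=x+t(X-\mathrm i\omega x)$ has the given projective tangent vector. Along it,
$$|\langle v,x(t)\rangle|^2=|\langle v,x\rangle|^2(1+\omega^2t^2),$$
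$$-\frac{d^2}{dt^2}\Big|_{t=0}\log H(x(t))=2\big((\operatorname{Re}z_H)^2+\rho_H^2-(\omega-\operatorname{Im}z_H)^2\big)\ge0,$$
with strict inequality for $-J$. Thus $g$ has positive second derivative along the curve. Since $g$ is critical at $y$, its Hessian is positive definite. ∎

**Lemma 5.2.** *Let $y_0,y_1$ lie in one component of $Y$, and put $m=\max(f_v(y_0),f_v(y_1))$. For every $m'>m$, they can be joined by a path in $\{f_v<m'\}$.*

*Proof.* Let $c$ be the infimum of those $m'$ for which such a path exists. Suppose $c>m$.

The set $\{(v',y):f_{v'}(y)\le c+1\}$ is compact modulo $G$. Indeed, on this set $h$ is bounded below and the distance from $v'$ to $D(y)$ is bounded above, so Proposition 4.3(b) applies.

By Lemma 5.1, each pair $(v',y)$ with $f_{v'}(y)=c$ has an open neighbourhood $U'\times U$ and a number $\delta>0$ with one of the following properties.

- **(I)** There is a smooth vector field on $U$, of length at most $1$, along which $f_{v''}$ decreases at rate at least $\delta$ for every $v''\in U'$.
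- **(II)** $U$ is a relatively compact ball, and for every $v''\in U'$ we have $f_{v''}>m$ on $U$ and $f_{v''}>c+\delta$ on $\partial U$.

By compactness, finitely many such neighbourhoods and their $G$-translates cover $\{|f-c|\le\delta\}$, for a common $\delta<\min(1,c-m)$.

Let $Y'$ be the component of $\{f_v<c+\delta\}$ containing $y_0$ and $y_1$. It misses every set $U$ of type (II) with $v\in U'$, because it misses $\partial U$ and $y_0\notin U$. So the sets of type (I) cover $Y'\cap\{f_v\ge c-\delta\}$.

Directional derivatives of a maximum of smooth functions are sublinear in the direction. A partition of unity therefore gives a smooth vector field on $Y'$, of length at most $1$, along which $f_v$ is nonincreasing, and decreases at rate at least $\delta$ wherever $f_v\ge c-\delta$. Its forward flow is complete, since the trajectories stay in a set $\{h\ge\varepsilon\}$, which is compact modulo isometries.

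Flow a path from $y_0$ to $y_1$ in $Y'$ for time $2$, and add the trajectories of its endpoints. This gives a path from $y_0$ to $y_1$ in $\{f_v\le c-\delta\}$, contradicting the definition of $c$. ∎

*Proof of Theorem B.* Take $y_0$ as in Proposition 4.3(c), and put $v=D(y_0)$. Choose a small closed ball $\mathcal O$ about $y_0$ on which $D$ is injective and which contains no other point of $\Gamma y_0$. Since $h$ is maximal at $y_0$,
$$m':=\min_{\partial\mathcal O}f_v>f_v(y_0).$$

Suppose $\gamma_n\in\Gamma$ and $\gamma_n\to1$ in $\mathrm{PU}(2,1)$. Then $f_v(\gamma_ny_0)\to f_v(y_0)$. By Lemma 5.2, for large $n$ there is a path from $y_0$ to $\gamma_ny_0$ in $\{f_v<m'\}$. This path cannot leave $\mathcal O$, so $\gamma_ny_0=y_0$.

Apply the same argument to conjugates of the sequence $(\gamma_n)$. It follows that for large $n$, $\gamma_n$ fixes three points of $\mathbb B$ not on a complex line. Hence $\gamma_n=1$ in $\mathrm{PU}(2,1)$. ∎

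## 6. Triangle groups

A $(p,q,r)$ representation is given by a triple with
$$u_1=4\cos^2\frac\pi p,\qquad u_2=4\cos^2\frac\pi q,\qquad u_3=4\cos^2\frac\pi r,\qquad P=\sqrt{u_1u_2u_3}\,e^{\mathrm i\psi}.$$
Thus $1\le u_1\le u_2\le u_3\le4$. Up to complex conjugation, the parameter $\psi$ ranges over the part of $[0,\pi]$ where $\eta>0$. The value $\psi=0$ gives the real Fuchsian representation, which is discrete and faithful.

Both $\eta$ and $u_3'$ are strictly decreasing in $\psi$. The element $W_A$ is elliptic if $u_3'<4$ and loxodromic if $u_3'>4$.

**Lemma 6.1.** *If $r<\infty$ and $u_3'>4$, then hypotheses 2 and 3 of Theorem B hold.*

*Proof.* By (2),
$$u_1'-u_3'=(u_3-u_1)(u_2-1)\ge0,\qquad u_2'-u_3'=(u_3-u_2)(u_1-1)\ge0 .$$
So all $u_i'>4$.

Fix $u_i=4\cos^2(\pi/N)$ and apply Markoff moves alternately to the other two entries. This gives triples $\{u_i,\gamma_m,\gamma_{m+1}\}$, where $\gamma_m=a+b\cos(2\pi m/N+\vartheta)$ by (1). Here $\gamma_0,\gamma_1<4$ and $\gamma_{-1},\gamma_2>4$. Hence $\gamma_m>4$ unless $m\equiv0,1\pmod N$.

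Let $\mathcal K$ be the finite set of numerical triples so obtained for $i=1,2,3$. A move leaving $\mathcal K$ keeps two entries greater than $4$ and replaces a smaller one. In general, (1) shows that
$$u_j,u_k>4\ \text{ and }\ u_i\le\max(u_j,u_k)\quad\Longrightarrow\quad u_i'>\max(u_j,u_k)+2\eta .$$
After such a move the new entry is the largest, so every further move that does not backtrack is of the same kind. Thus the new entry of a triple at distance $d\ge1$ from $\mathcal K$ exceeds $4+2\eta d$. There are finitely many triples at each distance, and the lemma follows. ∎

**Lemma 6.2.** *Suppose that at $\psi_0>0$ we have $u_3'\ge4$ and $W_B$ is not regular elliptic. Then $\psi_0<\pi$, and $W_B$ is loxodromic for all $\psi<\psi_0$ sufficiently near $\psi_0$.*

*Proof.* At $\psi=\pi$ we have $u_3'=(\sqrt{u_1u_2}-\sqrt{u_3})^2$. This is less than $4$ unless all $u_i=4$, and in that case $\eta=0$. So $\psi_0<\pi$ and $\sigma>0$.

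In the basis $n_i$, the form $J+tQ_2$ has diagonal entries $1$ and entries $-\frac12b_{ij}(1+\mathrm it)$ above the diagonal. Its determinant is the real cubic $\frac14(1+t^2)g(t)$, where
$$g(t)=\frac4{1+t^2}+\sigma t-4-\eta. \tag{12}$$
The roots are the negative reciprocals of the eigenvalues of $K_{W_B}$. So $W_B$ is loxodromic exactly when there are nonreal roots, and regular elliptic exactly when there are three distinct real roots.

We may therefore assume that at $\psi_0$ there is a multiple real root $t$. Put $\ell=4/(1+t^2)$. The equations $g=g'=0$ give
$$\sigma=\tfrac12\ell^2t,\qquad \eta=\tfrac12(\ell-2)(4-\ell).$$
Thus $t>0$ and $2<\ell<4$. Also $g''(t)$ has the sign of $3-\ell$.

Put $a_i=u_i-\ell$, and let $E_1,E_2,E_3$ be the elementary symmetric functions of the $a_i$. By (2), $\operatorname{Re}P=-\frac12\ell^2-E_1$. Hence
$$\partial_\psi g(t)=t\operatorname{Re}P+\sigma=-tE_1 .$$
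It suffices to prove that
$$E_1\ne0\quad\text{and}\quad(3-\ell)E_1\ge0. \tag{13}$$
Indeed, if $\ell\neq3$, then (13) shows that decreasing $\psi$ turns the double root into two nonreal roots. If $\ell=3$, the root is triple, and $\partial_\psi g\neq0$ gives two nonreal roots for all nearby $\psi\ne\psi_0$.

The principal $2\times2$ minors of the singular Hermitian matrix of $J+tQ_2$ are $-a_i/\ell$. So the $a_i$ are all nonnegative or all nonpositive. The identity $|P|^2=u_1u_2u_3$ becomes
$$E_1^2=\ell E_2+E_3. \tag{14}$$
Put $a_3'=u_3'-\ell$. Then $a_3'\ge4-\ell>0$ and $a_3'\ge a_3\ge a_2\ge a_1$. By (2) and (14),
$$a_3+a_3'=a_1a_2+(\ell-2)(a_1+a_2),\qquad a_3a_3'=a_2^2-a_1(a_2-a_1)-(\ell-3)a_1a_2. \tag{15}$$
The first equation shows that the $a_i$ do not all vanish, so $E_1\ne0$.

If the $a_i$ are nonpositive, then (14) gives $E_1^2\le\ell E_2\le\ell E_1^2/3$. So $\ell\ge3$.

If the $a_i$ are nonnegative and $\ell>3$, the second equation of (15) forces $a_1=0$ and $a_2=a_3=a_3'$. The first equation then gives $\ell=4$, which is impossible. This proves (13). ∎

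To pass to limits we use three standard facts.

- **(F1)** [CG] A subgroup of $\mathrm{PU}(2,1)$ with no fixed point in $\overline{\mathbb B}$ and no proper invariant totally geodesic submanifold is discrete or dense.
- **(F2)** (Zassenhaus; [R, Theorem 8.16]) There is an open neighbourhood $\Omega$ of $1$ in $\mathrm{PU}(2,1)$ whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup.
- **(F3)** [GM, §1] For a finitely generated group with no nontrivial nilpotent normal subgroup, the discrete faithful representations into $\mathrm{PU}(2,1)$ form a closed set.

*Proof of Theorem A.* The elements $W_A$ and $W_B$ are loxodromic at $\psi=0$, so they have infinite order in $\Delta$. Under a discrete faithful representation they therefore cannot be elliptic.

For the converse, we first show that the image is discrete whenever
$$0<\psi<\pi,\qquad u_3'>4,\qquad W_B\text{ is loxodromic}. \tag{16}$$
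For $r<\infty$ this follows from Theorem B and Lemma 6.1.

Suppose $r=\infty$. Replace every infinite entry of $(p,q,r)$ by a large integer, keeping $\psi$ fixed. The conditions (16) and $\eta>0$ persist. So our three generators are limits of generators of discrete groups.

The limit group acts irreducibly on $V$, because all $b_{ij}\neq0$. It preserves no totally real plane, because $P$ is not real. By (F1) it is discrete or dense. By (F2) and passage to the limit, all iterated commutators of a fixed length of its elements in $\Omega$ are trivial. If it were dense, the same would hold for all elements of $\Omega$, and $\mathrm{PU}(2,1)$ would be nilpotent. So it is discrete.

Now suppose that neither $W_A$ nor $W_B$ is elliptic at $\psi_0$. We may assume $\psi_0>0$. By Lemma 6.2, (16) holds on an interval $(\psi_0-\varepsilon,\psi_0)$, so the image is discrete throughout this interval.

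In a suitably normalized basis $n_i$, the matrix of each element of $\Delta$ depends analytically on $\psi$. For a nontrivial element it is nonscalar at $\psi=0$. So the representation is faithful for all but countably many $\psi$. The representation at $\psi_0$ is thus a limit of discrete faithful representations, and (F3) completes the proof. ∎

Since regular ellipticity is an open condition, Lemma 6.2 also shows that the discrete faithful parameters form an interval containing $\psi=0$. This is Schwartz's critical interval.

**An unfaithful example.** Consider the $(4,4,4)$ group with $u_3'=4\cos^2(\pi/n)$, in which $W_A$ has order $n$. Schwartz [S2, §4] proved discreteness for $n=5,6,7,8,12$ and expected it for all $n\ge5$. Theorem B gives it for every $n\ge7$, as follows.

Put $\zeta=2\cos(2\pi/n)>1$. Then $\eta=\zeta/2>\frac12$ and $\sigma>0$. The real roots of (12) are the solutions of $\sigma=\eta/t+4t/(1+t^2)$ with $t>0$. The right side has negative derivative when $\eta>\frac12$. So there is only one real root, it is simple, and $W_B$ is loxodromic.

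In the variables $u_i-2$, the cycle of Markoff moves that keeps an entry $\zeta$ is
$$\dots,\ \zeta^2+\zeta,\ \zeta,\ 0,\ 0,\ \zeta,\ \zeta^2+\zeta,\ \dots$$
with $\zeta^2+\zeta>2$. Let $\mathcal K$ consist of $(0,0,0)$ and the triples of this cycle, up to permutation. The proof of Lemma 6.1 then verifies hypotheses 2 and 3.
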